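\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\im}{im}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathcal E}
\newcommand{\TT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}

\title[Presentability by products and extreme proximality]{Presentability by products and extremely proximal actions of linear groups}
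\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kotschick and L\"oh gave a list of groups none of whose infinite subnormal subgroups is presentable by a product. We prove that an infinite finitely generated linear group in characteristic zero has this property if and only if it virtually admits a topologically free, extremely proximal action on the Cantor set. The group itself has such an action if and only if it is a Powers group, and if and only if it satisfies no mixed identity. Examples include $\PSL(n,\Z)$ and the torsion-free irreducible lattices of higher rank.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

In~\cite{KL1}, Kotschick and L\"oh found a group-theoretic obstruction to the domination of a closed manifold by a product. Here we consider the linear groups for which this obstruction persists in all infinite subnormal subgroups, and show that it always has the same dynamical cause. The basic notion is the following.

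\begin{defn}[\cite{KL1}]
An infinite group is \emph{presentable by a product} if it has two infinite subgroups that commute elementwise and generate a subgroup of finite index.
\end{defn}

Our starting point is this result from their second paper.

\begin{thm}[{\cite[Theorem~10.1]{KL}}]\label{t:KL}
In the following groups, no infinite subnormal subgroup is presentable by a product:
\begin{itemize}
\item[(H)] non-elementary hyperbolic groups,
\item[(N-P)] fundamental groups of closed non-positively curved rank one manifolds of dimension at least two,
\item[(LAT)] irreducible lattices in connected semisimple Lie groups of higher rank with finite centre,
\item[(MCG)] mapping class groups of closed oriented surfaces of positive genus,
\item[(OUT)] the groups $\Out(F_n)$ with $n\geq 2$,
\item[(END)] finitely generated groups with infinitely many ends.
\end{itemize}
\end{thm}

The proof uses Margulis's normal subgroup theorem for (LAT), and a cohomological form of negative curvature for the other five classes. Those five classes are now known to consist of acylindrically hyperbolic groups~\cite{Osin}. Yang~\cite{Yang} showed that, modulo a finite normal subgroup, such groups have a much stronger property.

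\begin{defn}
An action of $\Gamma$ on an infinite compact Hausdorff space $X$ is \emph{extremely proximal} if for all non-empty open $U,V\subset X$ there is a $g\in\Gamma$ with $g(X\setminus U)\subset V$. It is \emph{topologically free} if the fixed set of every $g\neq1$ has empty interior. We write $\EE$ for the class of countable groups having an action with both properties.
\end{defn}

Such an action is also called a topologically free extreme boundary. The class $\EE$ is closed under passage to non-trivial subnormal subgroups. Its members are Powers groups and are not presentable by products. Although extreme proximality is modelled on the boundary of a rank one space, we prove that among linear groups it accounts for every instance of the conclusion of Theorem~\ref{t:KL}, whatever the rank.

\begin{thm}\label{t:main}
For an infinite finitely generated group $\Gamma\subset\GL(n,\C)$ the following are equivalent:
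\begin{enumerate}
\item no infinite subnormal subgroup of $\Gamma$ is presentable by a product,
\item some finite index subgroup of $\Gamma$ embeds as a Zariski dense subgroup in a connected simple complex algebraic group of adjoint type,
\item every torsion-free finite index subgroup of $\Gamma$ is in $\EE$,
\item some finite index subgroup of $\Gamma$ is a Powers group.
\end{enumerate}
\end{thm}

We also determine when the passage to a subgroup is needed. A \emph{mixed identity} of $\Gamma$ is an element $w\neq1$ of $\Gamma\star\langle x\rangle$ such that $w(\gamma)=1$ for all $\gamma\in\Gamma$; see~\cite{HO}.

\begin{thm}\label{t:MIF}
For a non-trivial finitely generated group $\Gamma\subset\GL(n,\C)$ the following are equivalent: $\Gamma$ is in $\EE$; $\Gamma$ is a Powers group; $\Gamma$ has no mixed identity.
\end{thm}

In both theorems the space can be taken to be the Cantor set. For lattices we obtain:

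\begin{cor}\label{c:lat}
An irreducible lattice in a non-trivial connected semisimple Lie group with trivial centre and no compact factors is in $\EE$ if it is torsion-free, or cocompact, or if the complexified Lie algebra is simply laced. In particular $\PSL(n,\Z)\in\EE$ for all $n\geq2$.
\end{cor}

Some hypothesis is necessary, for $\PSp(2n,\Z)$ is not a Powers group when $n\geq2$.

The closest earlier results are these. De~la~Harpe and Kotschick~\cite[Section~5]{HK} proved that Zariski dense subgroups of simple groups are not presentable by products. The equivalence of (1) and~(2) is an elementary complement to this, and the substance of Theorem~\ref{t:main} is that these conditions imply (3) and~(4). Amrutam, Klisse and Pagliero~\cite{AKP} recently proved the Powers property, in a cyclic form, for discrete Zariski dense subgroups of $\PSL(n,k)$ containing a biproximal element, where $k$ is a local field. This settled the case of $\PSL(n,\Z)$, which was open in~\cite{KL}. Ozawa~\cite{Ozawa} and Vigdorovich~\cite{Vig} established another combinatorial property, $\mathrm{P}_{\mathrm{PHP}}$, for linear groups. Both properties follow from membership in $\EE$ by~\cite[Section~5]{AKP}. We know of no earlier construction of an extremely proximal action even for $\SL(3,\Z)$. Our actions are on subshifts; the action of $\SL(3,\Z)$ on its flag manifold is not extremely proximal.

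Section~\ref{s:prelim} contains elementary facts about $\EE$. Sections~\ref{s:thin}--\ref{s:small} develop three successive criteria for membership in $\EE$: a combinatorial one, a dynamical one and an algebraic one. In Section~\ref{s:identities} we show that the last criterion fails only in the presence of a mixed identity. We apply the criteria to linear groups in Section~\ref{s:linear} and to lattices in Section~\ref{s:lattices}. Section~\ref{s:final} returns to the list in Theorem~\ref{t:KL} and comments on positive characteristic. The examples are tabulated in the Appendix.

\section{Preliminaries}\label{s:prelim}

The arguments in this section are standard ping-pong arguments; compare~\cite{Harpe,Flores,AKP}. The groups need not be finitely generated.

\begin{lem}\label{l:flip}
Let $\Gamma$ act on an infinite compact Hausdorff space $X$. Suppose that for every non-empty open $U$ there is a $g_U\in\Gamma$ with $g_U(X\setminus U)\subset U$. Then $X$ has no isolated points and the action is extremely proximal.
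\end{lem}
\begin{proof}
An isolated point would force $|X|\leq2$. So any two non-empty open sets $U,V$ can be shrunk to be disjoint, and then $g_Vg_U(X\setminus U)\subset V$.
\end{proof}

A group $\Gamma\neq1$ is a \emph{Powers group}~\cite{Harpe} if, for every finite $F\subset\Gamma\setminus\{1\}$ and every $N$, there are a partition $\Gamma=C\sqcup D$ and elements $\gamma_1,\dots,\gamma_N$ such that $fC\cap C=\emptyset$ for $f\in F$ and the $\gamma_jD$ are pairwise disjoint. A subgroup is \emph{confined} if some finite $F\subset\Gamma\setminus\{1\}$ meets all its conjugates. Non-trivial normal subgroups are confined, as are finite index subgroups of infinite groups.

\begin{lem}\label{l:E}
If $\Gamma\in\EE$, then every confined subgroup of $\Gamma$ is in $\EE$, and hence so is every non-trivial subnormal subgroup. Moreover, $\Gamma$ is a Powers group and is not presentable by a product.
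\end{lem}
\begin{proof}
Given a finite $F\subset\Gamma\setminus\{1\}$, topological freeness provides a non-empty open $U_0\subset X$ with $fU_0\cap U_0=\emptyset$ for $f\in F$. If $g(X\setminus U)\subset U_0$, then each $g^{-1}fg$ maps $X\setminus U$ into $U$. By Lemma~\ref{l:flip}, confined subgroups therefore act extremely proximally. For the Powers property, fix $x\in X$, put $C=\{\gamma\mid\gamma x\in U_0\}$, and let the $\gamma_j$ map $X\setminus U_0$ into disjoint open sets.

Finally, suppose that infinite commuting subgroups $\Gamma_1,\Gamma_2$ generate a finite index subgroup. Then $\Gamma_1$ is normal in that subgroup, and so acts extremely proximally. Take $1\neq f\in\Gamma_2$ and a non-empty open $U$ with $U\cap fU=\emptyset$ and $U\cup fU\neq X$. An element of $\Gamma_1$ mapping $X\setminus U$ into $U$ also maps $X\setminus fU$ into $fU$, which is impossible.
\end{proof}

\begin{lem}\label{l:MIF}
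A Powers group has no mixed identity.
\end{lem}
\begin{proof}
Up to conjugacy, a mixed identity is $x^n$ with $n\neq0$, or $w=x^{n_1}a_1\cdots x^{n_k}a_k$ with $k\geq 1$, $n_i\neq0$ and $a_i\neq1$. Apply the Powers property with $N=4$ and a non-empty $F$ containing the $a_i$. We may assume $\gamma_1=1$. Put $D_j=\gamma_jD\neq\emptyset$ and $f_j=\gamma_jf\gamma_j^{-1}$ for some $f\in F$. Then $f_j^{\pm1}$ maps $\Gamma\setminus D_j$ into $D_j$. Hence $t=f_2f_3$ satisfies $t^nD\subset D_2\cup D_3\subsetneq C$ for all $n\neq0$. Thus $t^n\neq1$ and $w(t)C\subsetneq C$.
\end{proof}

\section{Thin families}\label{s:thin}

In this section we construct an extremely proximal action from a ping-pong property that can be iterated. For $E\subset\Gamma$ and $t\in\Gamma$ let $E[t]$ be the set of all products
\[
e_0t^{\pm1}e_1t^{\pm1}\cdots t^{\pm1}e_n,\qquad n\geq1,\quad e_0,e_n\in E,\quad e_1,\dots,e_{n-1}\in E\setminus\{1\},
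\]
with independent signs.

\begin{defn}
A \emph{thin family} in $\Gamma$ is a collection $\TT$ of subsets such that:
\begin{itemize}
\item[(T1)] $\TT$ contains the finite sets and is closed under subsets, finite unions, and left and right translations;
\item[(T2)] for every $E\in\TT$ there is a $t\in\Gamma$ with $E[t]\in\TT$ and $1\notin E[t]$.
\end{itemize}
\end{defn}

\begin{prop}\label{p:thin}
A countably infinite group with a thin family has a topologically free, extremely proximal action on the Cantor set.
\end{prop}

The space will consist of the ultrafilters on an ordered set with involution, as in the constructions of Sageev and Roller~\cite{Sageev,Roller}. We build the order in stages.

Let $\Omega=\Gamma\times\{+,-\}$, with $\Gamma$ acting by left multiplication, and let $a\mapsto a^*$ be the change of sign. A \emph{system} is a $\Gamma$-invariant preorder $\leq$ on $\Omega$ such that $a\leq b$ implies $b^*\leq a^*$, and $a\leq a^*$ never holds. It is \emph{thin} if $\{\gamma\mid a\leq\gamma b\}\in\TT$ for all $a,b$. Equality is a thin system. A set $p\subset\Omega$ is \emph{consistent} if there are no $a,b\in p$ with $a\leq b^*$.

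A maximal consistent set $\sigma$ contains exactly one element of each pair $\{a,a^*\}$. Indeed, if it contained neither, there would be $b,c\in\sigma$ with $a\leq b^*$ and $a^*\leq c^*$, whence $c\leq b^*$. It follows that $a\in\sigma$ and $a\leq b$ imply $b\in\sigma$. The maximal consistent sets form a non-empty closed invariant subset of $\{+,-\}^\Gamma$, and every consistent set is contained in one of them.

A \emph{window} is a non-empty finite set $Q=Q^*\subset\Omega$. For a thin system, the set
\[
E_Q=\{\gamma\in\Gamma\mid a\leq\gamma b\text{ for some }a,b\in Q\}
\]
is symmetric, contains $1$, and belongs to $\TT$.

\begin{lem}\label{l:move}
Let $p$ be a finite consistent set in a thin system, and let $1\neq f\in\Gamma$. Then $p\cup\{b,fb^*\}$ is consistent for some $b\in\Omega$.
\end{lem}
\begin{proof}
Choose a window $Q\supset p$ and an element $a\in Q$. Apply (T2) to $E=E_Q\cup\{f^{\pm1}\}$ and put $b=ta$. An inconsistency would place one of $t$, $ft$, $t^{-1}ft$ in $E$. As $E$ is symmetric and contains $1$, each possibility gives $1\in E[t]$.
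\end{proof}

\begin{lem}\label{l:extend}
Let $\leq$ be a thin system, $Q$ a window, and $p\subset Q$ consistent. There are a $t\in\Gamma$ and a thin system $\leq'$ that contains $\leq$, agrees with it on $Q$, and satisfies $a^*\leq' tb$ for all $a,b\in p$.
\end{lem}
\begin{proof}
Apply (T2) to $E=E_Q$. Let $\leq'$ be the preorder generated by $\leq$ and the new relations
\[
\gamma a^*\leq'\gamma t^{\pm1}b\qquad(\gamma\in\Gamma,\ a,b\in p).
\]
It is invariant and is reversed by $*$. Let $c,d\in Q$, and suppose that $c\leq'\gamma d$ but $c\not\leq\gamma d$. Then there is a chain
\[
c\leq\gamma_1a_1^*\leq'\gamma_1t^{\epsilon_1}b_1\leq\gamma_2a_2^*\leq'\dots\leq'\gamma_nt^{\epsilon_n}b_n\leq\gamma d
\]
with $n\geq1$, $\epsilon_i=\pm1$ and $a_i,b_i\in p$. Put $\gamma_{n+1}=\gamma$, $e_0=\gamma_1$ and $e_i=(\gamma_it^{\epsilon_i})^{-1}\gamma_{i+1}$. All $e_i$ lie in $E$. For $0<i<n$ we have $b_i\leq e_ia_{i+1}^*$, so $e_i\neq1$ because $p$ is consistent. Therefore
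\[
\gamma=e_0t^{\epsilon_1}e_1\cdots t^{\epsilon_n}e_n\in E[t].
\]
Since $1\notin E[t]$, the two preorders agree on $Q$. Every pair $\{a,a^*\}$ has a translate in $Q$, so $\leq'$ is a system. It is thin because $E\cup E[t]\in\TT$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:thin}]
Enumerate the pairs $(p_i,f_i)$, $i\geq 1$, with $p_i\subset\Omega$ finite and $f_i\neq1$. Starting from equality and any window, we define increasing sequences of thin systems $\leq_i$ and of windows $Q_i$. If $p_i$ is inconsistent for $\leq_{i-1}$, we change nothing. Otherwise Lemma~\ref{l:move} gives a consistent set $p_i'=p_i\cup\{b_i,f_ib_i^*\}$. We choose $Q_i\supset Q_{i-1}\cup p_i'$ and apply Lemma~\ref{l:extend} to $p_i\subset Q_i$, obtaining $t_i$ and $\leq_i$.

The union of the $\leq_i$ is a system that agrees with $\leq_{i-1}$ on $Q_i$. Let $X$ be its space of maximal consistent sets. The sets $U_i=\{\sigma\in X\mid p_i\subset\sigma\}$ form a basis of the topology. Suppose $U_i\neq\emptyset$. Then $p_i$ was consistent at stage $i$, so $p_i'$ is defined and is contained in some $\sigma\in U_i$. We have $f_i\sigma\neq\sigma$, because $f_ib_i\in f_i\sigma$ and $f_ib_i^*\in\sigma$. Thus the action is topologically free, and in particular $X$ is infinite.

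Any $\sigma\notin U_i$ contains $a^*$ for some $a\in p_i$, and hence contains $t_ip_i$. This means that $t_i^{-1}(X\setminus U_i)\subset U_i$. Lemma~\ref{l:flip} completes the proof.
\end{proof}

\section{Limit sets in projective space}\label{s:limit}

We now find thin families in linear groups. For finite $E$, the condition $1\notin E[t]$ can be arranged by the ping-pong method of Tits~\cite{Tits}; compare~\cite{Ozawa,AKP}. To iterate it, we have to keep control of the limit set of the infinite set $E[t]$.

Let $k$ be a local field of characteristic zero and $W$ a $k$-vector space of finite dimension $d\geq2$ with a non-degenerate symmetric form $B$. We write $a^\dagger$ for the adjoint of $a\in\End W$. For $x,y\in\PP(W)$ let $\pi_{x,y}\in\PP(\End W)$ be the rank one map with image $x$ and kernel $y^\perp$, so that $\pi_{x,y}^\dagger=\pi_{y,x}$.

\begin{prop}\label{p:limit}
Let a countable group $\Gamma$ act on $W$ preserving $B$ and a compact set $\Lambda\subset\PP(W)$. Assume:
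\begin{itemize}
\item[(L1)] $\Lambda$ spans $W$ and is irreducible in the Zariski topology;
\item[(L2)] for all $x,y\in\Lambda$, the map $\pi_{x,y}$ is a limit of elements of $\Gamma$ in $\PP(\End W)$;
\item[(L3)] for every $g\neq1$ there is an $x\in\Lambda$ with $B(x,gx)\neq0$.
\end{itemize}
Then $\Gamma$ has a thin family, and so $\Gamma\in\EE$.
\end{prop}

By (L1) and (L2), $\Gamma$ is infinite and every orbit in $\Lambda$ is dense. So finitely many translates of any non-empty open subset cover $\Lambda$. By irreducibility, proper Zariski closed subsets of $\Lambda$ are therefore nowhere dense. We fix norms on $W$ and $\bigwedge^2W$, use operator norms for endomorphisms, and put
\[
\delta([v],[w])=\frac{|B(v,w)|}{\|v\|\,\|w\|},\qquad
\kappa(a)=\frac{\|\bigwedge^2a\|}{\|a\|^2}.
\]
The function $\kappa$ is continuous on $\PP(\End W)$ and vanishes exactly at the rank one maps.

\subsection{A measure on the limit set}

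The next lemma is an elementary substitute for Guivarc'h's regularity theorem for stationary measures~\cite{Guiv}.

\begin{lem}\label{l:measure}
There are a probability measure $\nu$ on $\Lambda$ and constants $C,q>0$ such that $\nu\{x\mid\delta(x,z)\leq\epsilon\}\leq C\epsilon^q$ for all $z\in\PP(W)$ and $\epsilon>0$.
\end{lem}
\begin{proof}
Choose $x_1,\dots,x_d\in\Lambda$ spanning $W$, and $y\in\Lambda$ orthogonal to none of them. There are compact neighbourhoods $O_i\subset\Lambda\setminus y^\perp$ of the $x_i$ and an $\epsilon_0>0$ such that, for every $z$, we have $\delta(\cdot,z)>\epsilon_0$ on at least one $O_i$. By (L2), some $g_i\in\Gamma$ maps $\bigcup_jO_j$ into $O_i$. The Markov--Kakutani theorem gives a probability measure $\nu$ on $\bigcup_jO_j$ with $\nu=\frac1d\sum_i(g_i)_*\nu$.

Choose $M>1$ with $\delta(x,g_i^{-1}z)\leq M\delta(g_ix,z)$ for all $i,x,z$. The function $\phi(\epsilon)=\sup_z\nu\{x\mid\delta(x,z)\leq\epsilon\}$ satisfies $\phi(\epsilon)\leq(1-\frac1d)\phi(M\epsilon)$ for $\epsilon\leq\epsilon_0$. The claim follows with $M^{-q}=1-\frac1d$.
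\end{proof}

Each translate of $\nu$ satisfies the same estimate, with the same $q$ and another $C$. Call a subset of $\Lambda$ \emph{negligible} if all its translates are $\nu$-null. Closed negligible sets are nowhere dense.

\subsection{The thin family}

Consider a set $E\subset\Gamma$ with
\begin{equation}\label{eq:sum}
\sum_{g\in E\cup E^{-1}}\kappa(g)^q<\infty.
\end{equation}
Every limit in $\PP(\End W)$ of distinct elements of $E\cup E^{-1}$ then has rank one. Let $L(E)\subset\PP(W)$ be the compact set of images of these limits, and let $N(E)$ be the closed set of points of $\Lambda$ orthogonal to at least one point of $L(E)$. We define $\TT$ to consist of the sets satisfying~\eqref{eq:sum} for which $N(E)$ is negligible.

Condition (T1) holds, because translation changes $\kappa$ by a bounded factor and $N(\gamma E\gamma')\subset\gamma N(E)\cup\gamma'^{-1}N(E)$.

\begin{proof}[Proof of Proposition~\ref{p:limit}]
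It remains to verify (T2). Enlarging $E\in\TT$, we may assume that it is symmetric and contains $1$ and some $f\neq1$. Put $E'=E\setminus\{1\}$, and let $K$ be the closure of its image in $\PP(\End W)$.

The first step is to find candidates for $t$. By (L3) and Baire's theorem, a residual set of points $x\in\Lambda$ satisfies $x\notin N(E)$ and $B(x,ex)\neq0$ for all $e\in E'$. Choose such a point $x_+$, and then such a point $x_-$ outside the hyperplanes $(ex_+)^\perp$, $e\in E'$. We have
\[
B(x_i,ax_j)\neq0\qquad\text{for all }a\in K,\ i,j\in\{+,-\}.
\]
For $a\in E'$ this holds by construction and by the symmetry of $E'$. Any other $a\in K$ is $\pi_{y,z}$ with $y,z\in L(E)$, and then it holds because $x_\pm\notin N(E)$.

By compactness, $\{x_+,x_-\}$ has a compact neighbourhood $O$ in $\PP(W)$ with $B(x_\pm,ay)\neq0$ for all $a\in K$ and $y\in O$. Thus $KO$ is a well-defined compact set disjoint from $x_+^\perp\cup x_-^\perp$. If $t\in\Gamma$ tends to $\pi_{x_+,x_-}$, then $t^{-1}=t^\dagger$ tends to $\pi_{x_-,x_+}$. So there is a $c>0$ such that, for all $t$ sufficiently close to $\pi_{x_+,x_-}$, we have $t^{\pm1}KO\subset O$ and
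\begin{equation}\label{eq:norm}
\|av\|\geq c\,\|a\|\,\|v\|
\end{equation}
whenever $a\in K$ and $[v]\in O$, or $a=t^{\pm1}$ and $[v]\in KO$.

The second step is to estimate words. Let $\mathcal W$ be the set of formal words $u=e_0t^{\pm1}\cdots t^{\pm1}e_n$ with $n\geq1$ and all $e_i\in E'$. Let $H=H^{-1}\subset\Gamma$ be the set of their values. Define $\mu(u)$ to be the product of the numbers $c^{-2}\kappa(a)$ over all $2n+1$ letters $a$ of $u$. Applying~\eqref{eq:norm} to one letter at a time gives
\begin{equation}\label{eq:word}
\frac{\|\bigwedge^2u\|\,\|v\|\,\|v'\|}{\|uv\|\,\|uv'\|}\leq\mu(u)\qquad\text{for }[v],[v']\in O.
\end{equation}
In particular $\kappa(u)\leq\mu(u)$. Moreover $\sum_{u\in\mathcal W}\mu(u)^q=\sum_{n\geq1}A^{n+1}\eta^n$, where
\[
A=c^{-2q}\sum_{e\in E'}\kappa(e)^q,\qquad \eta=c^{-2q}\bigl(\kappa(t)^q+\kappa(t^{-1})^q\bigr).
\]
As $t$ approaches $\pi_{x_+,x_-}$, the number $\eta$ tends to zero. We can therefore fix $t$ so that
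\begin{equation}\label{eq:small}
\sum_{u\in\mathcal W}\mu(u)^q<\min\{\kappa(1),\kappa(f),\kappa(f^2)\}^q.
\end{equation}
Then $H$ satisfies~\eqref{eq:sum} and contains none of $1,f,f^2$. Since $E[t]$ lies in the union of the sets $f^{-i}Hf^{-j}$ with $i,j\in\{0,1\}$, we get $1\notin E[t]$. It remains to show that $N(H)$ is negligible.

The third step is to describe $L(H)$. Let $a$ be a limit of words $u_j\in\mathcal W$ with distinct values. As $O$ has interior in $\PP(W)$, there is a $y\in O$ outside $\ker a$, and $\im a=\lim u_jy$. After a diagonal choice of subsequence, one of two cases occurs.
\begin{enumerate}
\item The $u_j$ have a common initial segment $\gamma$, possibly empty, followed by pairwise distinct letters $e^{(j)}\in E'$ converging to some $b\in K$. Then $u_jy=\gamma e^{(j)}y_j$ with $y_j\in O$. Since $O$ misses $\ker b$, we get $\im a=\gamma\im b\in\Gamma L(E)$.
\item For each $n$, the first $2n+1$ letters of $u_j$ exist and are constant for large $j$. Then $\im a\in uO$ for infinitely many $u\in\mathcal W$.
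\end{enumerate}
Consequently a point of $N(H)$ lies in the negligible set $\Gamma N(E)$, or in infinitely many of the sets
\[
N_u=\{x\in\Lambda\mid x\perp uy\text{ for some }y\in O\},\qquad u\in\mathcal W.
\]

Finally, let $[w]\in N_u$ be orthogonal to $u[v]$ with $[v]\in O$, and write $x_+=[v']$. Contracting $uv\wedge uv'$ with $B(w,\cdot)$ gives $-B(w,uv')\,uv$. With~\eqref{eq:word} this yields $\delta([w],ux_+)\leq C'\mu(u)$, where $C'$ depends only on $B$ and the norms. By Lemma~\ref{l:measure} and~\eqref{eq:small}, we have $\sum_u\nu(\gamma N_u)<\infty$ for every $\gamma\in\Gamma$. The Borel--Cantelli lemma now shows that $N(H)$ is negligible.
\end{proof}

\section{Small automorphisms}\label{s:small}

Let $\fg$ be a complex semisimple Lie algebra and $G=\Aut(\fg)^\circ$. A pinning gives $\Aut(\fg)=G\rtimes D$, where $D$ is the group of diagram automorphisms. Call a dominant weight $\lambda\neq0$ \emph{admissible} if it lies in the root lattice and the irreducible module $V_\lambda$ is self-dual. Then $V_\lambda$ carries a non-degenerate invariant symmetric form $B$. Let $C_\lambda\subset V_\lambda$ be the closure of the orbit of a highest weight vector. This is an irreducible cone spanning $V_\lambda$.

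We say that an automorphism \emph{fixes} $\lambda$ if its image in $D$ does. These automorphisms act on $V_\lambda$, the pinned ones fixing the highest weight vector, and they preserve $B$ and $C_\lambda$.

\begin{defn}
An automorphism $g$ fixing $\lambda$ is \emph{$\lambda$-small} if $B(v,gv)=0$ for all $v\in C_\lambda$.
\end{defn}

This is a version of Tomanov's small elements~\cite{Tomanov}. It is also closely related to the domestic automorphisms of spherical buildings~\cite{PVM}.

\subsection{Groups without small elements}

\begin{prop}\label{p:nosmall}
Let $\Gamma\subset\Aut(\fg)$ be finitely generated, with Zariski closure containing $G$. If $\Gamma$ fixes an admissible weight $\lambda$ and has no non-trivial $\lambda$-small element, then $\Gamma\in\EE$.
\end{prop}
\begin{proof}
The objects $G$, $V_\lambda$, $B$, $C_\lambda$ are defined over $\mathbb Q$, and $\Gamma$ is defined over a finitely generated field. Some element of $\Gamma^\circ=\Gamma\cap G$ has an eigenvalue on $V_\lambda$ that is not a root of unity. Otherwise the eigenvalues, having bounded degree over that field, would be finite in number, and the character of $V_\lambda$ would be constant on $G$. A finitely generated field embeds in a local field in such a way that a given element of infinite multiplicative order has absolute value $\neq1$~\cite[Lemma~4.1]{Tits}. So we may regard $\Gamma$ as acting with unbounded image on the form $V$ of $V_\lambda$ over a local field $k$. Zariski density and smallness are unaffected by this change of field.

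We use the familiar device of limits of minimal rank; compare~\cite{BQ}. Let $S$ be the closure of $k\cdot\Gamma$ in $\End V$. It is a semigroup stable under $\dagger$, and $a^\dagger a$ is scalar for all $a\in S$. Unboundedness gives an $a\neq0$ in $S$ with $a^\dagger a=0$. So the least non-zero rank $r$ in $S$ is less than $\dim V$. The images of the rank $r$ elements form a compact invariant set $\mathcal P$ of totally isotropic subspaces.

Let $P=\im a$ and $Q=\im b$ with $a,b\in S$ of rank $r$. We observe:
\begin{enumerate}
\item[(a)] The pairing $B\colon P\times Q\to k$ is zero or perfect, because $a^\dagger b$ has rank $0$ or $r$.
\item[(b)] Some element of $S$ has image $P$ and kernel $Q^\perp$. Indeed, $V$ is irreducible, so $a\gamma b^\dagger\neq0$ for some $\gamma\in\Gamma$, and this product has rank $r$.
\item[(c)] For $g\neq1$ there is a $\gamma\in\Gamma$ such that $\gamma P$ and $g\gamma P$ are perfectly paired. To see this, work over $\bar k$. The map $a$ sends the closed spanning cone $C_\lambda$ into itself, so $P\otimes\bar k$ contains a non-zero $v\in C_\lambda$. The orbit $\Gamma^\circ v$ is Zariski dense in $C_\lambda$. Since $g$ is not small, $B(\gamma v,g\gamma v)\neq0$ for some $\gamma$, and (a) applies.
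\end{enumerate}

Let $W$ be the span of the lines $\bigwedge^rP\subset\bigwedge^rV$, $P\in\mathcal P$, divided by the radical of the induced form. By (a) and the irreducibility of $V$, none of these lines lies in the radical. They define a compact invariant spanning set $\Lambda\subset\PP(W)$. Its points are isotropic, so $\dim W\geq2$. Taking $r$-th exterior powers in (b) and (c) gives (L2) and (L3).

The semigroup $S$ is a finite union of right translates of the corresponding semigroup for $\Gamma^\circ$. Hence $\Gamma^\circ$ gives the same set $\mathcal P$, and (L2) holds for $\Gamma^\circ$ as well. So $\Lambda$ is the closure of an orbit of the Zariski connected group $\Gamma^\circ$. This proves (L1), and Proposition~\ref{p:limit} applies.
\end{proof}

\subsection{Recognising small elements}

Now let $\fg$ be simple, with highest root $\theta$ and highest short root $\theta'$. Both are admissible and fixed by $\Aut(\fg)$. In the simply laced case all roots count as long and as short. We number simple roots and fundamental weights as in Bourbaki. For a root $\alpha$ let $\fs_\alpha\cong\mathfrak{sl}_2$ and $S_\alpha\subset G$ be the associated subalgebra and subgroup.

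We use the following standard facts~\cite{Steinberg,CM}. Let $g=s\exp(n)$ be the Jordan decomposition of an automorphism. Then $s$ preserves a Borel subalgebra and a Cartan subalgebra $\ft$ in it. The algebra $\fg^s$ is reductive with Cartan subalgebra $\ft^s$, and its roots are restrictions of roots of $\fg$. The closure of the adjoint orbit of $n$ in $\fg^s$ contains $0$ and, if $n\neq0$, the long root vectors of some simple factor of $\fg^s$. The $\lambda$-small elements form a closed set invariant under conjugation by $G$. In particular, if $g$ is $\lambda$-small, then so is $s$.

\begin{lem}\label{l:test}
Let $\beta_1,\dots,\beta_m$ be roots such that the $\fs_{\beta_i}$ commute pairwise and $\sum\beta_i$ is Weyl conjugate to an admissible weight $\lambda$. Let $g=sa$, where $s$ preserves $\ft$ and permutes the $\beta_i$, and $a\in\prod S_{\beta_i}$. If $g$ restricts to the identity on none of the $\fs_{\beta_i}$, then $g$ is not $\lambda$-small.
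\end{lem}
\begin{proof}
Under $\bigoplus\fs_{\beta_i}$, the extremal vector of weight $\sum\beta_i$ generates a copy of $\bigotimes\fs_{\beta_i}$ in $V_\lambda$. Up to non-zero scalars, $B$ restricts to the product of the Killing forms, and $g$ acts in the natural way. If the $v_i\in\fs_{\beta_i}$ are nilpotent, then $v=\bigotimes v_i$ lies in $C_\lambda$. The number $B(v,gv)$ is a non-zero multiple of the product of the pairings of $gv_i$ with $v_j$, where $\beta_j=s\beta_i$. Distinct nilpotent lines of $\mathfrak{sl}_2$ pair non-trivially, and only the identity automorphism fixes all these lines. So every factor is non-zero for a general choice of the $v_i$.
\end{proof}

\begin{lem}\label{l:short}
Every $\theta'$-small element of $G$ is unipotent, and the closure of its class contains no short root element.
\end{lem}
\begin{proof}
By Lemma~\ref{l:test}, every short root is trivial on the semisimple part, and the short roots generate the root lattice. The second claim is Lemma~\ref{l:test} with $s=1$.
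\end{proof}

\begin{lem}\label{l:long}
Let $g=s\exp(n)$ and $\ft$ be as above, and let $\Phi_s$ be the set of long roots fixed by $s$. One of the following holds:
\begin{enumerate}
\item the closure of the $G$-class of $g$ contains an element $sa$, with $a\in S_\alpha$ and $\alpha\in\Phi_s$, that acts non-trivially on $\fs_\alpha$;
\item $g=s$ has finite order and acts trivially on $\fs_\alpha$ for all $\alpha\in\Phi_s$.
\end{enumerate}
If $g$ is $\theta$-small, then {\rm(2)} holds.
\end{lem}
\begin{proof}
Assume that (1) fails, so that $s$ is trivial on $\fs_\alpha$ for all $\alpha\in\Phi_s$. The centraliser of $s$ in the Weyl group acts irreducibly on $\ft^s$, as the Weyl group of the folded root system. Since $\theta\in\Phi_s$, the set $\Phi_s$ spans $(\ft^s)^*$. The element $s^6$ lies in the maximal torus, commutes with $s$, and is killed by $\Phi_s$. These conditions define a finite group, so $s$ has finite order.

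Because $\Phi_s$ spans, it contains a root of each simple factor of $\fg^s$. This root is long in its factor, since restriction to $\ft^s$ does not increase lengths. If $n\neq0$, the closure of the class of $g$ would thus contain $s\exp(e_\alpha)$ for a root vector $e_\alpha$ with $\alpha\in\Phi_s$, and (1) would hold. The last assertion follows from Lemma~\ref{l:test}.
\end{proof}

\begin{lem}\label{l:list}
Let $g\neq1$ satisfy alternative {\rm(2)} of Lemma~\ref{l:long}.
\begin{enumerate}
\item If $\fg$ is simply laced, then $g\notin G$.
\item If $\fg=\mathfrak{so}_N$ with $N\geq5$ and $g\in\PO_N$, then $g$ is the class of a reflection.
\item If $g$ induces a triality of $D_4$, then it is $G$-conjugate to a pinned triality.
\end{enumerate}
\end{lem}
\begin{proof}
The first statement is clear. For the second, use the usual coordinates $\epsilon_i$. If $N=2l+1$, the diagonal entries $t_1,\dots,t_l$ of $g$ satisfy $t_it_j^{\pm1}=1$ for $i\neq j$, so all equal $-1$. If $N=2l$, then $g$ is outer. It is a reflection on the plane of weights $\pm\epsilon_l$, and the same equations for $i,j<l$ make it $\pm1$ on the complement. In both cases $g$ is a reflection up to sign.

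For the third, write $g=t\tau$ with $\tau$ pinned and $t$ in the torus. The automorphism $\tau$ is trivial on $\fs_\alpha$ for the roots $\alpha$ that it fixes. Hence $\alpha_2(t)=1$ and $\alpha_1(t)\alpha_3(t)\alpha_4(t)=1$. This says that $t=t'\tau(t')^{-1}$ for some $t'$ in the torus.
\end{proof}

\section{Mixed identities}\label{s:identities}

We next show that if no weight is available for Proposition~\ref{p:nosmall}, then there is an identity. For inner automorphisms, the connection between identities and two kinds of small elements is due to Tomanov and Gordeev~\cite{Tomanov,Gordeev}. Related pairs of classes, including outer ones, occur in the work of Guralnick and Malle~\cite{GM}. We give a direct proof of the statement we need.

\begin{prop}\label{p:identity}
Let $\fg$ be simple and $\Gamma\subset\Aut(\fg)$. Suppose that $\Gamma$ contains a non-trivial $\lambda$-small element for every admissible $\lambda$ that it fixes. Then some $w\neq1$ in $\Gamma\star\langle x\rangle$ satisfies $w(x)=1$ for all $x\in G$.
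\end{prop}
\begin{proof}
Let $1\neq g\in\Gamma$ be $\theta$-small. Lemma~\ref{l:list} excludes the types $A_1$, $E_7$ and $E_8$. In each remaining case we specify a second weight $\lambda$, take a $\lambda$-small element $1\neq h\in\Gamma$, and write $R=xhx^{-1}$. The words below are non-trivial because $\Gamma$ and $x\Gamma x^{-1}$ generate their free product in $\Gamma\star\langle x\rangle$.

\smallskip
\emph{Types $C_l$ $(l\geq3)$, $F_4$ and $G_2$.} Take $\lambda=\theta'$. In these types every non-trivial unipotent class other than that of the long root elements has the short root elements in its closure~\cite{CM}. By Lemma~\ref{l:short}, for $x\in G$ we have $R=\exp(e)$ with $e$ a long root vector. Since two Borel subalgebras share a Cartan subalgebra, $e$ and $ge$ are root vectors for a common Cartan subalgebra. Their roots are not opposite, as $g$ is $\theta$-small. So $R$ and $gRg^{-1}$ lie in a common maximal unipotent subgroup. We take for $w$ the iterated commutator $[R,[R,\dots,[R,gRg^{-1}]\dots]]$ of length $\dim G$.

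\smallskip
\emph{Type $E_6$.} Take $\lambda=\omega_1+\omega_6$, which is conjugate to the sum of any two orthogonal roots. Let $s$ be the semisimple part of $h$. By Lemma~\ref{l:test} it cannot interchange $\alpha_1$ and $\alpha_6$, so it is inner. Suppose $\alpha(s)\neq1$ for a root $\alpha$. By the same lemma, all roots of the system $A_5$ orthogonal to $\alpha$ are trivial on $s$. The twenty roots making an angle $\pi/3$ with $\alpha$ form one orbit of the Weyl group of $A_5$, so they take a common value $c$ on $s$. Two of them add up to $\alpha$, so $c\neq1$. Two of them are orthogonal, contradicting Lemma~\ref{l:test}.

Hence $h$ is unipotent. By Lemma~\ref{l:test} again, the closure of its class misses the class $2A_1$. So $h$ is a long root element~\cite{CM}, and the previous word works.

\smallskip
\emph{The algebra $\mathfrak{sl}_N$, $N\geq3$.} Here $g$ is outer, say $gX=-MX^TM^{-1}$. Long root vectors are the matrices $X=vz^T$ with $z^Tv=0$, and
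\[
\operatorname{tr}(X\cdot gX)=-(z^TMz)(v^TM^{-1}v).
\]
One factor vanishes identically, so $M$ is antisymmetric and $N\geq4$.

Take $\lambda=\omega_2+\omega_{N-2}$. Points of $C_\lambda$ are given by pairs of $N\times2$ matrices $v,z$ with $z^Tv=0$. If $h$ were outer, with matrix $M'$, smallness would say that $\det(z^TM'z)\det(v^TM'^{-1}v)$ vanishes identically. A non-degenerate bilinear form $b$ would then satisfy $b(y,y)b(y',y')=b(y,y')b(y',y)$ identically. This is impossible, since the polynomial $b(y,y')$ is irreducible.

So $h$ is inner. Lifting it to $\GL(N,\C)$, we find that $\det(z^Thv)\det(z^Th^{-1}v)$ vanishes identically. Hence $hP\cap P\neq0$ for every plane $P$. Choose a vector $y$ that is not an eigenvector and lies outside $\im(h-c)$ for every eigenvalue $c$, and put $U=\langle y,hy\rangle$. For all $y'\notin U$ we have $hy'\in U+\C y'$. Since $\dim\C^N/U\geq2$, it follows that $\im(h-c)\subset U$ for a single $c$. By the choice of $y$, the map $h-c$ has rank one.

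Thus $R$ is represented by $1+vz^T$ for some vectors $v,z$, and $gR^{-1}g^{-1}$ by $1+Mzv^TM^{-1}$. Both products of the two rank one matrices vanish, as $M$ is antisymmetric. We take $w=[R,gRg^{-1}]$.

\smallskip
\emph{The algebra $\mathfrak{so}_N$, $N\geq5$, when $\Gamma$ induces no triality.} We may assume $\Gamma\subset\PO_N$, and then $g$ is a reflection. Take $\lambda=2\omega_1$. A lift of $h$ satisfies $(v,hv)=0$ for all isotropic $v$, so $h+h^{-1}=c$ is a scalar. The reflection $r_v$ in a non-isotropic vector $v$ sends $hv$ to $hv-cv=-h^{-1}v$. Therefore $r_vr_{hv}r_v=r_{h^{-1}v}$. With $r=xgx^{-1}$ we take $w=rhrh^{-1}rh^{-1}rh$.

\smallskip
\emph{Type $D_4$, when $\Gamma$ induces a triality.} By a reflection we now mean a $G$-conjugate of any of the three pinned involutions. Suppose first that $\Gamma$ contains a reflection $r$. Then it contains another one, $r'$, with a different image in $D$. Realise $r$ as a reflection of $\C^8$. The centraliser of $r'$ acts on $\PP(\C^8)$ through the spin representation of $\mathrm{Spin}_7$, which is transitive on non-isotropic lines. So every pair $(xrx^{-1},r')$ is conjugate to a pair of pinned involutions, and we take $w=(xrx^{-1}r')^3$.

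Now suppose that $\Gamma$ contains no reflection. By Lemma~\ref{l:list} we may assume that $g$ is a pinned triality. Take $\lambda=\omega_1+\omega_3+\omega_4=2\epsilon_1+\epsilon_2+\epsilon_3$, and let $s$ be the semisimple part of $h$. Lemma~\ref{l:test}, applied to $\alpha_1,\alpha_3,\alpha_4$, shows that $s$ does not induce a triality. Suppose that it induces an involution, say $\epsilon_4\mapsto-\epsilon_4$. Each $\alpha\in\Phi_s$ is $\pm\epsilon_i\pm\epsilon_j$ with $\{i,j,l\}=\{1,2,3\}$. Lemma~\ref{l:test}, applied to $\alpha,\epsilon_l-\epsilon_4,\epsilon_l+\epsilon_4$, excludes the first alternative of Lemma~\ref{l:long} for $h$. So $h$ would be a reflection. We conclude that $h\in G$.

The module $V_\lambda$ is the Cartan product of the three eight-dimensional representations of $\mathrm{Spin}_8$. Thus $B(v,hv)$ is a product of three corresponding factors, one of which vanishes identically. In that representation a lift of $h$ satisfies $h+h^{-1}=c$. It acts as a scalar on a maximal isotropic subspace: take an eigenspace if $c\neq\pm2$, and any such subspace containing $\im(h\mp1)$ if $c=\pm2$. So $h$ lies in the solvable radical of a maximal parabolic subgroup attached to a node $j\in\{1,3,4\}$. General elements of this radical are conjugate into the central torus of a Levi factor. Hence $h$ lies in the closure $Y_j$ of the union of the conjugates of that torus. It suffices to prove
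\begin{equation}\label{eq:triality}
[[y,gyg^{-1}],g^2yg^{-2}]=1\qquad\text{for all }y\in Y_j,
\end{equation}
for then $w$ is obtained by substituting $R$ for $y$.

As $g$ permutes the $Y_j$ cyclically, we may assume $j=1$, and by density that $y$ is a rotation of a general plane in $\C^8$. The group $G^g$ of type $G_2$ acts on $\C^8$ as the automorphism group of the octonions. A general plane lies in a quaternion subalgebra, and $G^g$ is transitive on these subalgebras~\cite{SV}. One of them is the fixed space of the long root subgroup $S_\theta\subset G^g$, spanned by the vectors of weights $\pm\epsilon_3,\pm\epsilon_4$. So after conjugation by $G^g$ we have $y\in S_{\alpha_3}S_{\alpha_4}$. The three commuting groups $S_{\alpha_1},S_{\alpha_3},S_{\alpha_4}$ are permuted cyclically by $g$. Thus $[y,gyg^{-1}]$ lies in one of them, and $g^2yg^{-2}$ lies in the product of the other two. This proves~\eqref{eq:triality}.
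\end{proof}

\section{Linear groups}\label{s:linear}

In this section we prove the two main theorems. Consider the following condition on a non-trivial group $\Delta$:
\begin{itemize}
\item[$(*)$] if $A$ and $A'$ are non-trivial subgroups, possibly equal, whose normalisers have finite index, then $[A,A']\neq1$.
\end{itemize}
A group without mixed identities satisfies $(*)$. Otherwise, for non-trivial $a\in A$ and $a'\in A'$, the word $[x^Nax^{-N},a']$ would be a mixed identity for a suitable $N\geq 1$.

\begin{lem}\label{l:structure}
If $\Delta\subset\GL(n,\C)$ satisfies $(*)$, then it embeds in $\Aut(\fg)$ for a semisimple $\fg$ in such a way that its Zariski closure contains $G$, it permutes the simple factors of $\fg$ transitively, and the stabiliser of each factor acts faithfully on that factor.
\end{lem}
\begin{proof}
The group $\Delta$ is infinite, for otherwise a cyclic subgroup would violate $(*)$. Any $A$ as in $(*)$ is infinite, for otherwise its centraliser would have finite index. Any two such subgroups intersect non-trivially: if a finite index subgroup $N$ normalises both, then $1\neq[A\cap N,A'\cap N]\subset A\cap A'$.

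Let $H$ be the Zariski closure of $\Delta$, and let $\fg_1,\dots,\fg_m$ be the simple factors of its Lie algebra modulo the radical. Let $K_i$ consist of the elements of $\Delta$ that fix $\fg_i$ pointwise. Each $K_i$ is normalised by $\Delta\cap H^\circ$. The group $\Delta\cap H^\circ\cap K_1\cap\dots\cap K_m$ is solvable and normal, so it is trivial by $(*)$. By the first paragraph, $m\geq1$ and some $K_i$ is trivial. Take for $\fg$ the sum of the factors in the $\Delta$-orbit of this $\fg_i$.
\end{proof}

\begin{prop}\label{p:linear}
Let $\Delta\subset\GL(n,\C)$ be finitely generated and satisfy $(*)$. If $\Delta$ is torsion-free, or has no mixed identity, then $\Delta\in\EE$.
\end{prop}
\begin{proof}
Embed $\Delta$ in $\Aut(\fg_1\oplus\dots\oplus\fg_m)$ as in Lemma~\ref{l:structure}, and let $\Delta_1\subset\Aut(\fg_1)$ be the stabiliser of $\fg_1$. We claim that $\Delta_1$ fixes an admissible weight $\lambda_1$ for which it has no non-trivial small element. If $\Delta$ is torsion-free, the highest root will do, by Lemma~\ref{l:long}. In the other case, failure of the claim would give a word $w$ as in Proposition~\ref{p:identity}. Then $w(x^N)$ with $N=[\Delta:\Delta\cap G]$ would be a mixed identity of $\Delta$.

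Transport $\lambda_1$ by $\Delta$ to weights $\lambda_i$ of all the $\fg_i$. Their sum $\lambda$ is admissible and fixed by $\Delta$. For $1\neq g\in\Delta$ and $v=\bigotimes v_i$ with $v_i\in C_{\lambda_i}$, the number $B(v,gv)$ is, up to a non-zero constant, the product of the pairings of $gv_i$ with $v_j$, where $g\fg_i=\fg_j$. A factor with $j\neq i$ is not identically zero, because the cones span. A factor with $j=i$ is not identically zero, by faithfulness and the choice of $\lambda_1$. As $\prod C_{\lambda_i}$ is irreducible, $g$ is not $\lambda$-small. Now apply Proposition~\ref{p:nosmall}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:MIF}]
Combine Lemmas~\ref{l:E} and~\ref{l:MIF} with Proposition~\ref{p:linear}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Assume (1), and let $\Delta$ be torsion-free of finite index. Suppose that $A,A'\subset\Delta$ violate $(*)$. Choose a finite index normal subgroup $N$ of $\Gamma$ normalising both. Then $(A\cap N)(A'\cap N)$ is normal in $N$ and is presentable by a product, contrary to (1). So $\Delta$ satisfies $(*)$, and Proposition~\ref{p:linear} gives (3).

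Selberg's lemma and Lemma~\ref{l:E} show that (3) implies (4). A Powers subgroup $\Delta$ of finite index satisfies $(*)$ by Lemma~\ref{l:MIF}. In the notation of Lemma~\ref{l:structure}, the group $\Delta\cap G$ then embeds Zariski densely in a simple factor of $G$. So (4) implies (2).

Finally, let $\Gamma_0$ be a subgroup as in (2) and let $H$ be infinite and subnormal in $\Gamma$. In a simple adjoint group, non-trivial normal subgroups and finite index subgroups of Zariski dense subgroups are Zariski dense. Thus $H\cap\Gamma_0$ is Zariski dense. If $H$ were presentable by a product, a finite index subgroup of $H\cap\Gamma_0$ would have two commuting infinite normal subgroups. Both would be Zariski dense, making the simple group Abelian. This proves (1).
\end{proof}

\section{Lattices}\label{s:lattices}

For lattices the criteria can be applied without the case analysis of Section~\ref{s:identities}.

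\begin{proof}[Proof of Corollary~\ref{c:lat}]
The lattice is finitely generated and, being irreducible, projects injectively to each simple factor. By Borel's density theorem it becomes Zariski dense in a simple complex adjoint group $G$, namely that factor if it is complex, and its complexification otherwise; see~\cite{Margulis}. By Lemmas~\ref{l:long} and~\ref{l:list}, there are no non-trivial $\theta$-small elements in the lattice if it is torsion-free or if $G$ is simply laced. A cocompact lattice consists of semisimple elements, so by Lemma~\ref{l:short} it has no non-trivial $\theta'$-small elements. In each case Proposition~\ref{p:nosmall} applies.
\end{proof}

\begin{ex}\label{ex:NP}
The fundamental group of a closed irreducible locally symmetric manifold of non-compact type is linear, torsion-free, and virtually an irreducible lattice. By Theorem~\ref{t:main} it is in $\EE$, and so is a Powers group. In higher rank this is one of the entries left open in~\cite[Table~1]{KL}.
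\end{ex}

\begin{ex}\label{ex:Sp}
Let $n\geq2$. Let $g\in\Sp(2n,\Z)$ be $-1$ on one hyperbolic plane and $1$ on its complement. The symplectic form satisfies $\omega(v,gv)=0$ for all $v$, so transvections along $v$ and $gv$ commute. For a transvection $h$ we obtain the mixed identity $[xhx^{-1},gxhx^{-1}g^{-1}]$; compare~\cite{Tomanov}. By Lemma~\ref{l:MIF}, $\PSp(2n,\Z)$ is not a Powers group. Yet it has no non-trivial finite normal subgroup, and all its torsion-free subgroups of finite index are in $\EE$.
\end{ex}

\section{Final remarks}\label{s:final}

\subsection{Subnormal subgroups of the original examples}

All six cases of Theorem~\ref{t:KL} now have a common strengthening.

\begin{cor}
Every group $\Gamma$ in Theorem~\ref{t:KL} has a finite normal subgroup $K$ and a finite index subgroup $\Gamma_0\supset K$ such that, for every infinite subnormal subgroup $H\subset\Gamma$, the image of $H\cap\Gamma_0$ in $\Gamma_0/K$ is in $\EE$.
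\end{cor}
\begin{proof}
By Lemma~\ref{l:E} it suffices to arrange $\Gamma_0/K\in\EE$. In case (LAT), divide the Lie group by its centre and its compact factors, and use Selberg's lemma and Corollary~\ref{c:lat}. The other cases are due to Yang~\cite{Yang}: an acylindrically hyperbolic group modulo its maximal finite normal subgroup is in $\EE$.
\end{proof}

The argument for (LAT) makes no use of the normal subgroup theorem. By Lemma~\ref{l:E}, chains of normal subgroups of $\Gamma_0/K$ may moreover be replaced by chains of confined subgroups.

\subsection{Positive characteristic}

Our theorems apply over every field of characteristic zero, since finitely generated fields of characteristic zero embed in $\C$. Theorem~\ref{t:main} does not extend to all fields.

\begin{ex}\label{ex:two}
The finitely generated group $\Sp(6,\mathbb F_2[t])$ is Zariski dense in $\Sp_6$, so it satisfies condition (1) by the last paragraph of the proof of Theorem~\ref{t:main}. Every finite index subgroup contains a transvection $h$ and an element $g=\left(\begin{smallmatrix}1&S\\0&1\end{smallmatrix}\right)$ with $S\neq0$ symmetric with zero diagonal. Again $\omega(v,gv)=0$ for all $v$, and the identity of Example~\ref{ex:Sp} holds. So no finite index subgroup is a Powers group.
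\end{ex}

\section*{Appendix: Overview of the examples}

None of the groups in the table has an infinite subnormal subgroup presentable by a product. Lattices are understood to be irreducible, in Lie groups as in Corollary~\ref{c:lat}.

\begin{center}
\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|ccc}
$\Gamma$ & Powers & in $\EE$ & virtually in $\EE$\\ \hline
$\PSL(n,\Z)$, $n\geq3$ & yes, \cite{AKP} & yes, Cor.~\ref{c:lat} & yes\\
torsion-free or cocompact lattice & yes & yes, Cor.~\ref{c:lat} & yes\\
irreducible locally symmetric & yes & yes, Ex.~\ref{ex:NP} & yes\\
$\PSp(2n,\Z)$, $n\geq2$ & no, Ex.~\ref{ex:Sp} & no & yes, Thm.~\ref{t:main}\\
$\Sp(6,\mathbb F_2[t])$ & no & no & no, Ex.~\ref{ex:two}
\end{tabular}
\end{center}

\end{document}
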